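\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\cC{\mathcal{C}}
\def\cK{\mathcal{K}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cR{\mathcal{R}}
\def\cV{\mathcal{V}}
\def\cZ{\mathcal{Z}}
\def\tmu{\tilde\mu}
\def\tW{\tilde W}
\def\bv{\mathbf{v}}
\def\be{\mathbf{e}}
\def\sL{\mathsf{L}}
\def\eps{\epsilon}
\def\ph{\varphi}

\begin{document}

\title{Exponential mixing for dispersing billiard flows with cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider planar dispersing billiards with finitely many corners and cusps, where the vertex of a cusp may be a flat point of any finite order. Cusps make the billiard map mix slowly. We show that the billiard flow nevertheless has exponential decay of correlations for all H\"older continuous observables. No condition is imposed on the trajectories which leave the corners and cusps.
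\end{abstract}
\tableofcontents

\section{Introduction}

Let $Q$ be the closure of a bounded planar domain whose boundary is a finite union of disjoint Jordan curves. We assume that $\partial Q$ is made of finitely many walls, each convex inward, which meet at vertices with interior angles in $[0,2\pi)$. A vertex with angle zero is a \emph{cusp}. Except at the cusps, the walls are $C^3$ and have positive curvature $\cK$, up to and including their endpoints.

Near a cusp we require that, in Cartesian coordinates $(s,y)$ centered at the vertex, the table be given by $s\ge0$, $-y_-(s)\le y\le y_+(s)$, where $y_\pm(0)=y_\pm'(0)=0$ and
\begin{equation}\label{cusp}
y_\pm''(s)\asymp s^{\beta-2},\qquad |y_\pm'''(s)|\le Cs^{\beta-3}.
\end{equation}
Here $\beta\ge2$ is a real number which may depend on the cusp, and $\asymp$ means that the ratio of the two sides stays between positive constants. Tangent circles give $\beta=2$, while for $\beta>2$ the vertex is a flat point. The billiard flow $(\Phi^t)$ acts on $\Omega=Q\times\mathbf S^1$, and we write $\mu$ for the normalized Liouville measure on $\Omega$.

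A trajectory can undergo arbitrarily many collisions during one visit to a cusp, and the effect of this on the billiard map is well understood. For $\beta=2$, Machta \cite{Ma83} predicted correlations of order $1/n$. The upper bound was proved in \cite{CM07,CZ08}, and a limit theorem with normalization $\sqrt{n\log n}$ in \cite{BCD11}. For a cusp at a flat point, Zhang \cite{Zh17} obtained the bound $\cO(n^{-1/(\beta-1)})$, and Jung and Zhang \cite{JZ18} showed that Birkhoff sums obey a stable law of index $\beta/(\beta-1)$. Functional versions are in \cite{JPZ20,MV20}.

The visits to a cusp last only a bounded time, so one may ask whether this slow mixing is seen at all in physical time. Faster decay for the flow was anticipated in \cite[Section 5.6]{CY00}. B\'alint and Melbourne \cite{BM08} raised the possibility that it is exponential, and proved for $\beta=2$ that it is faster than any polynomial. Their result needs observables which are smooth along the flow, and so excludes the position and the velocity. To our knowledge it has remained the best bound for a table with a cusp. For finite horizon Sinai billiards, which have neither cusps nor corners, Chernov \cite{Ch07} proved a stretched exponential bound, and Baladi, Demers and Liverani \cite{BDL18} an exponential one. Our goal is to settle the question for tables with cusps.

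\begin{theorem}[Exponential mixing for billiard flows with cusps]\label{thm:1}
Let $Q$ be a dispersing table as above, with cusps satisfying \eqref{cusp}. There is $c>0$ such that for every $\gamma\in(0,1]$, some $C>0$, all $f,g\in C^\gamma(\Omega)$ and all $t\ge0$,
$$
\big|\mu(f\cdot g\circ\Phi^t)-\mu(f)\mu(g)\big|\le C\|f\|_{C^\gamma}\|g\|_{C^\gamma}\,e^{-c\gamma t}.
$$
\end{theorem}

\noindent{\bf Remark:} Incoming and outgoing vectors are not identified in $\Omega$, so the theorem covers the velocity autocorrelation function. In \cite{JZ18} the axis of the cusp has to hit the opposite wall perpendicularly, and in \cite{JPZ20} it may not end in another cusp. We need no such condition, and no complexity assumption at the corners. Ergodicity, due to Reh\'a\v cek \cite{Re95} for $\beta=2$, is proved along the way. The constant $c$ is not explicit.

\medskip
Let us describe the proof. We induce on the free flights which are not confined to a corner, so that the flow is a suspension over a map $F$ with a bounded roof. Following Dolgopyat \cite{Do98}, we study $F$ twisted by a frequency $b$. As in Liverani's work \cite{Li04}, the cancellation for large $b$ comes from the contact form, and as in \cite{Ts10} it is found near the scale $|b|^{-1/2}$. We measure functions by their averages over unstable curves, in the spirit of \cite{CD09,DZ11}.

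We construct neither a Markov tower nor an approximate foliation. A curve of size $\ell$ recovers in time $\cO(|\log\ell|)$. If we aim only for a small exponential rate, then passing to scale $\ell$ costs an arbitrarily small power of $\ell$, and any error which is a fixed power of $\ell$ can be absorbed. It is therefore enough to linearize $F$ for a short logarithmic time near most points.

The geometric input is a growth lemma for all our tables. It rests on a distortion estimate which telescopes along the collisions in a cusp. At the corners we use the idea of De Simoi and T\'oth \cite{DT14} of counting only the branches with no nearly grazing collision.

Section \ref{sec:prelim} sets up the induced map and states its geometric properties. Sections \ref{sec:low} and \ref{sec:high} treat bounded and high frequencies, and Section \ref{sec:main} deduces Theorem \ref{thm:1}. The geometric statements are proved in Sections \ref{sec:growth} and \ref{sec:erg}, independently of Sections \ref{sec:low}--\ref{sec:main}. The letters $C$ and $c$ stand for large and small positive constants whose values may vary from one occurrence to the next.

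\section{Preliminaries}\label{sec:prelim}

\subsection{The induced map and corner series}

At each vertex with angle less than $\pi$ we cut off a small curvilinear triangle by a straight segment. At a cusp this triangle is $\{s\le s_0\}$. What remains of the interior of $Q$ is a connected open set $Q_0$. We \emph{mark} the vertices, the ends of the cutting segments, and finitely many boundary points outside the triangles, so that the marked points divide $\partial Q$ into open \emph{arcs} of total curvature less than $1$.

A \emph{chord} is an oriented segment which lies in the interior of $Q$ except for its two ends, where it meets arcs transversally. The set $\cM$ of chords is the usual collision space with a null set removed, and $T$ denotes the billiard map. Let $M$ be the set of chords meeting $Q_0$, that is, those whose ends are not in the same triangle. Their lengths are at least some $\tau_0>0$. Let $\cR$ be the first return time to $M$, and $F=T^{\cR}$.

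The passage from $x$ to $Fx$, with its $N=\cR(x)$ collisions, is called a \emph{step}. Unless these collisions take place in a cusp, $N$ is bounded \cite[Ch.~2]{CM06}. In a cusp they form a \emph{corner series}. Let $s_n$ be the abscissa of the $n$th collision, and $\ph_n\in(0,\pi)$ the angle between the velocity and the tangent to the wall pointing to the vertex. Tangencies are not counted as collisions.

\begin{lemma}[Corner series]\label{series}
Every corner series is finite, and $\ph_n$ increases with $n$. With $\sigma=s_1$:\\
(1) $s_n\le C\sigma$ for all $n$, $s_N\asymp\sigma$, and $\ph_1,\ \pi-\ph_N\le C\sigma^{\beta-1}$;\\
(2) $\ph_{n+1}-\ph_n\asymp s_n^{\beta-1}+s_{n+1}^{\beta-1}$;\\
(3) $s_n^\beta\sin\ph_n\ge c\sigma^{2\beta-1}$ for $1<n<N$, and $N\le C\sigma^{-C}$;\\
(4) the time from the first collision to the last is at most $C\sigma$.
\end{lemma}

Sharper estimates for more special cusps are in \cite{CM07,Zh17,JPZ20}. We prove the lemma in Section \ref{sec:growth}. By (4), the duration of a step is bounded.

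We describe a chord by its line $\{tv+pv^\perp:t\in\mathbb R\}$, where $v=(\cos\theta,\sin\theta)$, and we let $t_-<t_+$ be the values of $t$ at its start and its end. Then $(\theta,p)$ are local coordinates on $\cM$. Distances, discs, segments and derivatives refer to these coordinates. The area $d\theta\,dp$ is the invariant measure $\sin\ph\,dr\,d\ph$, where $r$ is arclength on $\partial Q$. Let $\tmu$ be its normalized restriction to $M$.

Let $d(x)\le1$ be the largest radius for which the disc $B(x,d(x))$ exists in $\cM$. The lines which are tangent to a wall or contain a marked point form finitely many curves of finite length, and each line carries a bounded number of chords. Hence
\begin{equation}\label{area}
\text{area}\{x\in\cM:d(x)<\delta\}\le C\delta .
\end{equation}
At the end of $x$ we have $\sin\ph\ge c\,d(x)$, and the distance to the cusps is at least $c\,d(x)$. Indeed, otherwise a small rotation or translation would make the chord singular. So on $B(x,d(x)/2)$ we have $|Dt_+|\le C/d(x)$, and the reflected line is a $C^2$ function with first and second derivatives bounded by $Cd(x)^{-C}$.

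For $x\in M$, let $\varrho(x)$ be the supremum of all $\varrho\le d(x)$ such that, on $B(x,\varrho)$, the function $\cR$ is constant and the maps $T^k$, $k\le\cR$, have first and second derivatives bounded by $1/\varrho$. We put $\varrho(x)=0$ if $Fx$ is undefined. We will twice use the following elementary fact.

\begin{lemma}[Compositions]\label{compose}
Let $K\ge2$ and $n\le K$. For $1\le k\le n$, let $f_k$ be an area preserving map of a planar disc $B(x_{k-1},1/K)$ with $\|D^2f_k\|\le K$, and let $x_k=f_k(x_{k-1})$. Suppose that the derivatives $A_k$ of $f_k\circ\dots\circ f_1$ at $x_0$ have norm at most $K$. Then these compositions are defined on $B(x_0,K^{-10})$, with first derivatives at most $2K$ and second derivatives at most $K^{10}$.
\end{lemma}
\begin{proof}
Translate each $x_k$ to the origin. Since $\|A_k^{-1}\|=\|A_k\|$, the map $A_k^{-1}f_kA_{k-1}$ is tangent to the identity and has second derivative at most $K^4$. On $B(0,2K^{-10})$ its derivative is within $2K^{-6}$ of the identity. By induction, the compositions of these maps have first derivative at most $2$ and second derivative at most $8K^5$ on $B(0,K^{-10})$. Now multiply by $A_k$.
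\end{proof}

\subsection{Unstable vectors and the contact form}

A tangent vector $(d\theta,dp)$ displaces the direction of a chord by $\omega=d\theta$, and displaces its point $t$ sideways by $\xi=dp+t\,d\theta$. We reverse the signs of both at each collision. Then $\dot\xi=\omega$ and $\dot\omega=0$ during a flight. At a collision $\xi$ is continuous and, for suitable orientations of $r$ and $\ph$,
\begin{equation}\label{jacobi}
\omega^+=\omega^-+R\xi,\qquad R=\frac{2\cK}{\sin\ph},\qquad dr=\frac{\xi}{\sin\ph},\qquad d\ph=\frac{\omega^-+\omega^+}2 ;
\end{equation}
see \cite[Ch.~3]{CM06}. At the first and last collisions of a corner series, Lemma \ref{series}(1) gives $R\ge c/\sigma$ and $R\ge c(\sin\ph)^{-1/(\beta-1)}$. The minimum of $\sin\ph_n$ is attained at one of these two. So in every step
\begin{equation}\label{Rbound}
R_1,R_N\ge c,\qquad \max_nR_n\ge c\,(\min_n\sin\ph_n)^{-c}.
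\end{equation}

Fix a large constant $A$. A vector at $x\in M$ is \emph{unstable} if $\xi/\omega\in[\tau_0/2,2A]$ at the end of $x$, and \emph{strictly unstable} if $\xi/\omega\in[\tau_0,A]$ there. The norm of an unstable vector is comparable to $|\omega|$. The constant vector $\bv=(1,\tau_0+\max_{q\in Q}|q|)$ is strictly unstable everywhere. Since $R_N\ge c$, the derivative $DF$ takes every nonzero vector with $\xi\omega\ge0$ at the end of $x$ to a strictly unstable one. On an unstable vector it multiplies $|\omega|$ by a factor
\begin{equation}\label{expand}
\Lambda\ge1+\tfrac12\tau_0\max_nR_n\ge\lambda>1 .
\end{equation}
The matrices which propagate $(\xi,\omega)$ are nonnegative, and for an unstable vector $|\xi|+|\omega|$ never decreases. So for every unstable unit vector $\mathbf u$, and every $k$ up to the $n$th return to $M$,
\begin{equation}\label{positive}
\|DT^k\|\le C|DF^n\mathbf u| .
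\end{equation}

Let $\Gamma_x(t)\in\Omega$ be the trajectory which runs along $x$, with time equal to the coordinate $t$ of its line. Then $\Gamma_x(t)=\Gamma_{Fx}(t-\tau(x))$, where
$$\tau(x)=\sum_{k<\cR(x)}\big(t_+(T^kx)-t_-(T^{k+1}x)\big).$$
This differs from the duration of the step by $t_--t_-\circ F$. So $\tau$ is bounded, and its Birkhoff sums satisfy $\tau_n\ge cn-C$. For $q=tv+pv^\perp$ we have $v\cdot dq=dt-p\,d\theta$, and the restriction of $v\cdot dq$ to a wall is unchanged by reflection. Therefore
\begin{equation}\label{contact}
d\tau=p\,d\theta-F^*(p\,d\theta).
\end{equation}
The same holds for the partial sums of $\tau$, with $T^k$ in place of $F$.

\subsection{Standard curves}

A \emph{standard curve} is a $C^2$ map $W:(0,1)\to M$ with unstable tangent vectors and $|W''|\le|W'|$. Its \emph{size} is $|W|=\int|\omega|\,du$. This is comparable to its length, and it is at most $\pi$ by \eqref{jacobi}. Curves and functions defined on a subinterval are always rescaled affinely to $(0,1)$, so that a piece of a standard curve is standard. Partitions are countable, and are taken up to null sets.

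\begin{lemma}[Growth Lemma]\label{growth}
There are $a,\vartheta\in(0,1)$ with the following property. For every standard curve $W$ and $n\ge1$, there is a partition of $(0,1)$ into intervals $J$ such that the curves $W_J=F^nW|_J$ are standard and
$$
\sum_J|J|\,|W_J|^{-1/2}+\int_0^1\varrho(F^nW(u))^{-a}\,du\le C\big(1+\vartheta^n|W|^{-1/2}\big).
$$
\end{lemma}

\begin{proposition}[Weak mixing]\label{weakmix}
Every eigenfunction of $F$ in $L^2(\tmu)$ is constant. In particular the flow is ergodic.
\end{proposition}

These are proved in Sections \ref{sec:growth} and \ref{sec:erg}. To integrate over $M$ we foliate it by the maximal segments $W_x\ni x$ parallel to $\bv$. They are standard curves with $|W_x|\ge c\,d(x)$, so \eqref{area} gives
\begin{equation}\label{foliation}
\int_M|W_x|^{-1/2}\,d\tmu(x)<\infty .
\end{equation}

\section{Preliminary case: bounded frequencies}\label{sec:low}

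For $z\in\mathbb C$ let $U_zh=e^{-z\tau}\,h\circ F$. Given a standard curve $W$ and a Lipschitz function $\psi$ on $(0,1)$, put
$$
S_W(u)=\int_{W|(0,u)}p\,d\theta,\qquad \langle G,\psi\rangle_W=\int_0^1\psi\,e^{zS_W}\,G(W)\,du .
$$
With $\|\psi\|=\sup|\psi|+\operatorname{Lip}\psi$, our two norms are
$$
\|G\|_*=\sup_{W,\ \|\psi\|\le1}|W|^{1/2}\,|\langle G,\psi\rangle_W|,\qquad
\|h\|_\varrho=\sup_{\{\varrho>0\}}\big(|h|+\varrho|Dh|\big).
$$
In the first, $G$ is a bounded Borel function, defined at almost every point of each standard curve. In the second, $h$ is $C^1$ on $\{\varrho>0\}$.

It is convenient to treat all times up to an arbitrary $\bar n$ at once. For a small $\eps>0$, give $\mathbb C^{\bar n+1}$ the norm $|G|=\max_{0\le n\le\bar n}e^{\eps n}|G_n|$, and let $\sL G=(0,G_0,\dots,G_{\bar n-1})$. Thus $\|\sL\|\le e^\eps$ and $\sL^{\bar n+1}=0$. We consider functions $G,h:M\to\mathbb C^{\bar n+1}$, with $\|h\|_\varrho<\infty$, which satisfy
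\begin{equation}\label{equation}
G=h+\sL U_zG,\qquad |\operatorname{Re}z|\le\eps .
\end{equation}
The main example is $h=(h_0,0,\dots,0)$ and $G_n=U_z^nh_0$. Since $G$ is bounded,
$$\cN:=\|G\|_*+(1+|z|)\|h\|_\varrho$$
is finite. No constant below depends on $\bar n$ or $h$.

\begin{theorem}[Estimate at a fixed frequency]\label{thm:2}
Let $b\in\mathbb R$. Suppose that $b=0$, or that the unitary operator $U_{ib}$ has no eigenfunctions in $L^2(\tmu)$. Then there are $\eps,C>0$ such that, for $|z-ib|\le\eps$, every solution of \eqref{equation} satisfies
$$\|G\|_*\le C\big(\|h\|_\varrho+\mathbf 1_{\{b=0\}}|\tmu(G)|\big).$$
\end{theorem}

Taking $z=0$ and $h_0=\phi-\tmu(\phi)$ gives equidistribution of standard curves: for some $\eps_1>0$,
\begin{equation}\label{equi}
\Big|\int_0^1\phi(F^nW)\,du-\tmu(\phi)\Big|\le Ce^{-\eps_1n}|W|^{-1/2}\|\phi\|_\varrho .
\end{equation}

The next two subsections apply to all frequencies, and their constants do not depend on $z$ or on the small number $\eps$. With $a$ as in Lemma \ref{growth}, we fix
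$$\kappa=1/200,\qquad c_0=\kappa a/8,\qquad \zeta=\kappa c_0 .$$

\subsection{Averages over short curves}

Iterating \eqref{equation} gives
\begin{equation}\label{iterate}
G-\sL^nU_z^nG=\sum_{i<n}\sL^iU_z^ih=\cO\big(ne^{C\eps n}\|h\|_\varrho\big).
\end{equation}
By \eqref{contact}, the function $S_W-\tau_n(W)-S_{F^nW}$ is constant on any interval where $F^nW$ is smooth. So for any partition such that the curves $W_J=F^nW|_J$ are standard,
\begin{equation}\label{push}
\langle U_z^nG,\psi\rangle_W=\sum_J|J|\,c_J\,\langle G,\psi_J\rangle_{W_J},\qquad |c_J|\le Ce^{C\eps n},\quad\|\psi_J\|\le\|\psi\| .
\end{equation}
Apply this and Lemma \ref{growth} with the least $n\ge1$ for which $\vartheta^n\le|W|^{1/2}$. If $\eps$ is small enough, we obtain for every standard curve
\begin{equation}\label{weak}
|\langle G,\psi\rangle_W|\le C|W|^{-\zeta}\cN\|\psi\| .
\end{equation}

\subsection{Sliding along stable directions}

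Let $\cV=\sum_{i\ge0}(1+i)^{-2}\varrho^{-a}\circ F^i\ge1$. Then $\cV\circ F^m\le(1+m)^2\cV$, and by Lemma \ref{growth},
\begin{equation}\label{Vint}
\int_0^1\cV(F^nW)\,du\le C\big(1+\vartheta^n|W|^{-1/2}\big),\qquad n\ge1 .
\end{equation}
Let $\ell>0$ be small. We call $x$ \emph{$\ell$-good} if $\varrho(F^ix)\ge\ell^\kappa$ for all $i\ge0$ with $\lambda^i\le1/\ell$. At all other points $\cV\ge\ell^{-4c_0}$. So if $|W|\asymp\ell$ and $W$ contains no $\ell$-good point, then \eqref{weak} gives
\begin{equation}\label{bad}
|\langle G,\psi\rangle_W|\le C\ell^{2c_0}\cN\|\psi\|\int_0^1\cV(W)\,du .
\end{equation}

For an $\ell$-good point $x$, let $m=\cO(|\log\ell|)$ be the first time at which $|DF^m(x)\bv|\ge\ell^{-4\kappa}$. By \eqref{positive} we have $\|DF^i(x)\|\le C\ell^{-5\kappa}$ for $i\le m$. Lemma \ref{compose} with $K=\ell^{-6\kappa}$ then gives
\begin{equation}\label{linear}
\|DF^i\|\le2\ell^{-6\kappa},\qquad\|D^2F^i\|\le\ell^{-1/3}\qquad\text{on }B(x,\ell^{1/2}),\quad i\le m .
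\end{equation}
Let $\be=\be(x)$ be a unit vector which $DF^m(x)$ takes to a multiple of $(0,1)$. As this image is not unstable, $\be$ has $\xi\omega<0$ at the end of $x$. Since $t_+$ is nearly constant on $B(x,\ell^{1/2})$, the vector $\be$ is uniformly transversal to all unstable vectors in this disc. Preservation of area gives $|DF^m(x)\be|\le C\ell^{4\kappa}$.

We now compare two standard curves $W,\tW$ whose corresponding points are joined by short segments in $M$. Such a pair is called
\begin{itemize}
\item \emph{$\ell$-close} if $|W|\in[\ell,2\ell]$ and $|W-\tW|,\ |W''|,\ |\tW''|\le\ell^{1+\kappa}$;
\item \emph{$\ell$-parallel} if $|W|\in[\ell/2,2\ell]$, both curves lie in $B(x,C_0\ell)$ for an $\ell$-good point $x$, and $\tW(u)-W(u)$ is parallel to $\be(x)$ for all $u$.
\end{itemize}
Here $C_0$ is a large constant depending only on the table. Let $S(y,\tilde y)$ be the integral of $p\,d\theta$ over the segment $[y,\tilde y]$, and put
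$$
\Delta(W,\tW;\psi)=\int_0^1\psi\,e^{zS_W}\Big(G(W)-e^{zS(W,\tW)}G(\tW)\Big)du .
$$
Direct differentiation gives, with $\wedge$ the determinant in the coordinates $(\theta,p)$,
\begin{equation}\label{stokes}
\big(S_W+S(W,\tW)-S_{\tW}\big)'=\tfrac12(\tW-W)\wedge(W'+\tW').
\end{equation}

\begin{lemma}[Sliding]\label{slide}
If $\ell$ is small and $|z|\le\ell^{-2-\kappa/2}$, then every $\ell$-close or $\ell$-parallel pair satisfies
$$|\Delta(W,\tW;\psi)|\le C\ell^{c_0}\cN\|\psi\|\int_0^1\cV(W)\,du .$$
\end{lemma}

\begin{proof}
Let $\|\psi\|\le1$. By an \emph{error at scale $\ell$} we mean a term bounded by $C\ell^{2c_0}\cN\int\cV(W)\,du$. We reduce each kind of pair to the other.

\emph{From close to parallel.} For an $\ell$-close pair, interpolation gives $|W'-\tW'|\le C\ell^{1+\kappa}$. The right side of \eqref{stokes} is $\cO(\ell^{2+\kappa})$, so its product with $z$ is $\cO(\ell^{\kappa/2})$. Thus \eqref{weak} applies to both terms of $\Delta$. If $W$ has no $\ell$-good point, then $\Delta$ is itself an error, as in \eqref{bad}.

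Otherwise, take an $\ell$-good $x$ on $W$, and define $\chi(u)$ by requiring that $\tW(\chi(u))-W(u)$ be parallel to $\be(x)$. By transversality, $\chi$ is defined on an interval $I$ of length at least $1-C\ell^\kappa$, and $\|\chi-\mathrm{id}\|_{C^2}\le C\ell^\kappa$. The pair $(W,\tW\circ\chi)$ on $I$ is $\ell$-parallel.

Compare the integral defining $\Delta$ with the same integral over $I$ for the new pair. They differ first by end pieces of $W$ and $\tW$ of relative length $\cO(\ell^\kappa)$. These contribute $\cO(\ell^{\kappa-2\zeta}\cN)$, by \eqref{weak}. They also differ in the weight given to $G$ along $\tW$. The two phases at $\tW(\chi(u))$ differ by the area of a triangle with sides $\cO(\ell^{1+\kappa})$, and their derivatives differ by $\cO(\ell^{2+\kappa})$, by \eqref{stokes}. After the change of variable $\chi$, this difference is therefore an average over a piece of $\tW$ against a function of Lipschitz norm $\cO(\ell^{\kappa/2})$. By \eqref{weak} it is an error at scale $\ell$.

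\emph{From parallel to close.} Consider an $\ell$-parallel pair, let $m\ge1$ be the time associated with $x$, and put $\ell_1=\ell^{1+\kappa}$. Write $y=W(u)$ and $\tilde y=\tW(u)$. By \eqref{contact}, for $i\le m$,
\begin{equation}\label{transport}
S(y,\tilde y)-\tau_i(\tilde y)=-\tau_i(y)+\int_{F^i[y,\tilde y]}p\,d\theta .
\end{equation}
Substitute \eqref{iterate}, with $n=m$, into $\Delta$. The curves $F^i[y,\tilde y]$ have length $\cO(\ell^{1-6\kappa})$, and $\varrho\ge\ell^\kappa/2$ on them. So the terms containing $h$ add up to at most $Cme^{C\eps m}\ell^{1-7\kappa}(1+|z|)\|h\|_\varrho$, which is an error.

Put $\Lambda=\|DF^m(x)\|\ge c\ell^{-4\kappa}$. By \eqref{linear}, the curves $F^mW$ and $F^m\tW$ have speed comparable to $\Lambda\ell$ and second derivative $\cO(\Lambda\ell)$, and
$$|F^mW-F^m\tW|\le C\ell^{1+4\kappa}+C\ell^{5/3}\le\ell_1^{1+\kappa}.$$
Cut $(0,1)$ into intervals $J$ on which $F^mW$ has size in $[\ell_1,2\ell_1]$. Then $|J|\le C\ell^{5\kappa}$, and the rescaled second derivatives are $\cO(\ell_1\ell^{5\kappa})$. So the resulting pairs $(W_J,\tW_J)$ are $\ell_1$-close.

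For $i=m$, write the integral in \eqref{transport} as $S(F^my,F^m\tilde y)+E(u)$, so that $E$ is the area between $F^m[y,\tilde y]$ and $[F^my,F^m\tilde y]$. Regard these two families of paths as maps of the unit square. By \eqref{linear} they differ by $\cO(\ell^{5/3})$ in $C^1$, and their derivatives are $\cO(\ell^{1-6\kappa})$. Hence $\|E\|_{C^1}\le C\ell^{5/2}$ and $\|e^{zE}-1\|\le C\ell^{1/3}$. By \eqref{weak} on the curves $\tW_J$, dropping $E$ produces another error. Thus, up to errors at scale $\ell$,
$$\Delta(W,\tW;\psi)=\sL^m\sum_J|J|\,c_J\,\Delta(W_J,\tW_J;\psi_J),\qquad|c_J|\le Ce^{C\eps m}.$$

\emph{Iteration.} We alternate the two reductions at the scales $\ell_j=\ell^{(1+\kappa)^j}$. Every round produces at least one factor $\sL$, so after $\bar n+1$ rounds only errors remain. The round at scale $\ell_i$ multiplies the bounds on all later errors by at most $C(1+m)^2e^{C\eps m}\le\ell_i^{-\zeta}$, where $(1+m)^2$ comes from $\cV\circ F^m$. Since $\prod_{i<j}\ell_i^{-\zeta}\le\ell_j^{-\zeta/\kappa}=\ell_j^{-c_0}$, the total is at most $C\sum_j\ell_j^{c_0}\,\cN\int\cV(W)\,du$. The lemma follows.
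\end{proof}

\subsection{Proof of Theorem \ref{thm:2}}

Here the constants may depend on $b$. Let $\delta=\ell^{1+\kappa}$. On the compact set $\{d\ge2\delta\}$, let $G^\delta$ be the convolution of $G$ with a standard mollifier supported in $B(0,\delta)$. Put $G^\delta=0$ elsewhere. Integrating first along segments parallel to $\bv$, we get from \eqref{weak} that on $\{d\ge2\delta\}$
\begin{equation}\label{moll}
|G^\delta|+\delta|DG^\delta|\le C\delta^{-\zeta}\cN .
\end{equation}
We claim that if $W$ is standard with strictly unstable tangent vectors, then
$$
|\langle G-G^\delta,\psi\rangle_W|\le C\delta^c\cN\|\psi\|\Big(|W|^{-1/2}+\int_0^1\cV(W)\,du\Big).
$$
For $|W|<\ell^{1/2}$ this follows from \eqref{weak} and \eqref{moll}. Otherwise cut $W$ into pieces with sizes in $[\ell,2\ell]$; their second derivatives are $\cO(\ell^{3/2})$. For a piece with no $\ell$-good point, use \eqref{bad} and the same argument with \eqref{moll}. Any other piece forms an $\ell$-close pair with each of its translates by at most $\delta$. For such a pair, $e^{zS(W,\tW)}-1$ has Lipschitz norm $\cO(\delta)$. So Lemma \ref{slide} and \eqref{weak}, averaged over the translates, prove the claim.

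Combining the claim with \eqref{iterate}, \eqref{push}, \eqref{Vint} and Lemma \ref{growth}, we find that for all standard $W$ and $n\ge1$,
\begin{equation}\label{approx}
|\langle G-\sL^nU_z^nG^\delta,\psi\rangle_W|\le Ce^{C\eps n}\big(n\|h\|_\varrho+\delta^c\cN\big)|W|^{-1/2}\|\psi\| .
\end{equation}
Take $n=1$, and fix $\delta=\delta_1$ small enough to absorb the term with $\|G\|_*$. This gives
\begin{equation}\label{first}
\cN\le C_1\big(\|h\|_\varrho+\sup|G^{\delta_1}|\big).
\end{equation}

For $d(x)\ge2\delta_1$ we can write $G^{\delta_1}(x)=\tmu(\phi_xG)+\mathbf 1_{\{b=0\}}\tmu(G)$. The functions $\phi_x$ are bounded in $C^1$, form a compact set in $L^2$, and have mean zero if $b=0$. Integrate \eqref{approx} over the foliation in \eqref{foliation} to get
$$
|\tmu(\phi_xG)|\le C_2e^{C\eps n}\big(n\|h\|_\varrho+\delta^c\cN\big)+e^{\eps n}|\tmu(\phi_xU_z^nG^\delta)| .
$$
Fix $\delta$ with $C_2\delta^c\le1/(8C_1)$. By \eqref{moll}, the weighted components $e^{\eps k}G_k^\delta/\cN$ lie in a fixed compact subset of $L^2$. The operator $U_{ib}$ has continuous spectrum; for $b=0$ this holds on functions of mean zero, by Proposition \ref{weakmix}. Hence $\tmu(\phi_xU_{ib}^n\phi)\to0$ along a sequence of $n$ of density one, uniformly for $\phi_x$ and $\phi$ in our two compact sets. Fix $n$, independent of $G$ and $\eps$, such that $|\tmu(\phi_xU_{ib}^nG^\delta)|\le\cN/(16C_1)$.

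Finally take $\eps$ so small that $e^{C\eps n}\le2$ and $|\tmu(\phi_xU_z^nG^\delta)|\le\cN/(8C_1)$ for $|z-ib|\le\eps$. Then $C_1|\tmu(\phi_xG)|\le C\|h\|_\varrho+\cN/2$, and the theorem follows from \eqref{first}.\qed

\section{Intermediate case: high frequencies}\label{sec:high}

In this section we obtain an estimate which is uniform in the frequency. We slide all the short curves in a small disc onto one segment. By \eqref{stokes} they arrive with different oscillating phases, and so they are nearly orthogonal.

\begin{theorem}[Uniform decay at high frequencies]\label{thm:3}
There are $\eps,B>0$ such that, for $|\operatorname{Re}z|\le\eps$, $|\operatorname{Im}z|\ge B$ and $n\ge0$,
$$\|U_z^nh\|_*\le(1+|z|)\,e^{-\eps n}\|h\|_\varrho .$$
\end{theorem}

\begin{proof}
It is enough to show that $\|G\|_*\le\cN/2$ for every solution of \eqref{equation}. Let $b=\operatorname{Im}z$, and define $\ell$ and $\Theta$ by
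$$|b|\,\ell^2=\ell^{-\kappa/4}=\Theta .$$
Let $W$ be standard and $\|\psi\|\le1$. If $|W|<\ell$, then \eqref{weak} gives $|W|^{1/2}|\langle G,\psi\rangle_W|\le C\ell^{1/4}\cN$. So assume that $|W|\ge\ell$.

Take the least $n$ with $\vartheta^n\le\ell$ and $e^{-\eps_1n}\le\ell^6$, and let $\nu$ be the image of Lebesgue measure under $F^nW$. Then $\nu(\cV)\le C$. Let $\Pi$ be a parallelogram within distance $\cO(\ell)$ of an $\ell$-good point, whose widths are at least $\ell\Theta^{-1/2}$. Applying \eqref{equi} to a smooth majorant of its indicator gives
\begin{equation}\label{spread}
\nu(\Pi)\le C\,\text{area}(\Pi).
\end{equation}

We estimate the sum in \eqref{push}, after taking out the common factor $Ce^{C\eps n}$. By \eqref{weak} and Lemma \ref{growth}, the curves of size less than $\ell^{1/2}$ contribute $\cO(\ell^{1/5}\cN)$. Cut the others into pieces $W_j$ with sizes in $[\ell,2\ell]$ and masses $\nu_j$, so that $|W_j''|\le C\ell^{3/2}$. By \eqref{bad}, the pieces with no $\ell$-good point contribute $\cO(\ell^{c_0}\cN)$. Choose a maximal $\ell$-separated set of $\ell$-good points, which has $\cO(\ell^{-2})$ elements. Assign each remaining piece to one of these points within distance $\ell$ of it.

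Fix such a point $x$, and consider only the pieces assigned to it. By \eqref{spread}, $\sum_j\nu_j\le C\ell^2$. Use the coordinates $(X,Y)\mapsto x+\ell(X\bv+Y\be)$. Each $W_j$ is a graph $Y=Y_j(X)$ over an interval $I_j\subset[-C,C]$, and $Y_j$ is within $\cO(\ell^{1/2})$ of an affine function $\bar Y_j$ with bounded coefficients. Together with its projection onto $\{Y=0\}$, the curve $W_j$ forms an $\ell$-parallel pair. For this pair, the right side of \eqref{stokes} is $\ell^2(\bv\wedge\be)\,Y\,dX/du$.

Let $\hat G(X)=e^{zS(x,x+\ell X\bv)}G(x+\ell X\bv)$. By Lemma \ref{slide}, the term of $W_j$ may be replaced by $\nu_j\int k_j\hat G\,dX$, where
$$
k_j(X)=\mathbf 1_{I_j}(X)\,\psi_j(X)\exp\Big(ib\ell^2(\bv\wedge\be)\int_0^X\bar Y_j\Big).
$$
The scalar function $\psi_j$ has bounded Lipschitz norm. It includes the Jacobian $du/dX$, and the factors coming from $\operatorname{Re}z$ and from $Y_j-\bar Y_j$. Summed over all $j$ and $x$, the cost of these replacements is $\cO(\ell^{c_0}\cN)$.

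Divide the $X$-axis into cells of length $\Theta^{-2}$, and let $\bar G$ be the average of $\hat G$ on each cell. By \eqref{weak}, $|\bar G|\le C\ell^{-2\zeta}\cN$. On a cell inside $I_j$, the function $k_j$ differs from a constant by $\cO(\Theta^{-1})$ in the rescaled Lipschitz norm. Applying \eqref{weak} to these cells, and to the two incomplete cells at the ends of $I_j$, gives $|\int k_j(\hat G-\bar G)|\le C\Theta^{-1}\ell^{-2\zeta}\cN$. So with $k=\sum_j\nu_jk_j$,
\begin{equation}\label{box}
\Big|\int k\hat G\,dX\Big|\le C\ell^{-2\zeta}\cN\big(\|k\|_{L^2}+\Theta^{-1}\ell^2\big).
\end{equation}

Suppose that $\sup_{[-C,C]}|\bar Y_j-\bar Y_{j'}|\ge\Theta^{-1/2}$. Then the phase of $k_j\overline{k_{j'}}$ is a polynomial of degree at most two, with a nonconstant coefficient of size at least $c\Theta^{1/2}$. Van der Corput's lemma gives $|\int k_j\overline{k_{j'}}|\le C\Theta^{-1/4}$. For fixed $j$, all the remaining pieces $W_{j'}$ lie in the strip $|Y-\bar Y_j(X)|\le2\Theta^{-1/2}$. By \eqref{spread}, their total mass is at most $C\ell^2\Theta^{-1/2}$. Therefore
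$$\|k\|_{L^2}^2\le\sum_{j,j'}\nu_j\nu_{j'}\Big|\int k_j\overline{k_{j'}}\Big|\le C\ell^4\Theta^{-1/4}.$$

We now sum \eqref{box} over the $\cO(\ell^{-2})$ points $x$ and use \eqref{iterate}. Since $\|h\|_\varrho\le\ell^2\cN$,
$$
|\langle G,\psi\rangle_W|\le Ce^{C\eps n}\big(n\ell^2+\ell^{c_0}+\ell^{\kappa/32-2\zeta}\big)\cN .
$$
All the exponents are positive, and $n\le C|\log\ell|$ with $C$ independent of $\eps$. For small $\eps$ the right side is thus at most $C\ell^c\cN$. Taking $B$ large completes the proof.
\end{proof}

\begin{corollary}\label{cor}
For each real $b\ne0$ there are $\eps,C>0$ such that $\|U_z^nh\|_*\le Ce^{-\eps n}\|h\|_\varrho$ whenever $|z-ib|\le\eps$.
\end{corollary}
\begin{proof}
An eigenfunction of $U_{ib}$ has constant modulus by ergodicity, so its $k$th power is an eigenfunction of $U_{ikb}$. For large $k$, however, Theorem \ref{thm:3} and \eqref{foliation} give $\tmu(\phi\,U_{ikb}^nh)\to0$ for all $\phi,h\in C^1_c(M)$, so $U_{ikb}^n\to0$ weakly. Hence $U_{ib}$ has no eigenfunctions, and Theorem \ref{thm:2} applies.
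\end{proof}

\section{Proof of the main theorem}\label{sec:main}

Suppose first that $f$ and $g$ are smooth, vanish near $\partial Q\times\mathbf S^1$, and that $\mu(g)=0$. Let $\cC_g(t)=\mu(f\cdot g\circ\Phi^t)$, and let $\hat\cC_g(z)$ be its Laplace transform. For $x\in M$ put
$$g_z(x)=\int e^{-zt}g(\Gamma_x(t))\,dt,$$
where the integral runs from the start of $x$ to the start of $Fx$. Define $f_z$ in the same way. In the coordinates $(x,t)$ the measure $\mu$ is a constant multiple $c_Q$ of $d\tmu\,dt$. So for $\operatorname{Re}z>0$,
\begin{equation}\label{laplace}
\hat\cC_g(z)=\mathcal E(z)+c_Q\sum_{n\ge1}\tmu(f_{-z}\,U_z^ng_z).
\end{equation}
The term $\mathcal E$ accounts for pairs of times in the same step. It is entire, and it is $\cO(\|f\|_\infty\|g\|_\infty)$ in the strip $|\operatorname{Re}z|\le1$, to which we restrict from now on.

Write $g_z$ as a sum of integrals over the chords $T^kx$, whose total length is bounded. Then \eqref{contact} gives $|Dg_z|\le C(1+|z|)\|g\|_{C^1}\max_{k\le\cR}\|DT^k\|$. The maximum is at most $1/\varrho$, and also at most $C\|DF\|$. In particular $\|g_z\|_\varrho\le C(1+|z|)\|g\|_{C^1}$. Next,
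\begin{equation}\label{pairing}
|\tmu(\phi\,U_zG)|\le C(1+|z|)\|G\|_*\qquad\text{if }|\phi|\le1\text{ and }|D\phi|\le\|DF\| .
\end{equation}
To see this, use \eqref{foliation} and partition each segment $W$ by Lemma \ref{growth} with $n=1$. By \eqref{positive}, the function $e^{-zS_W}\phi(W)$ has rescaled Lipschitz norm $\cO(1+|z|)$ on each piece. The estimate applies to $\phi=f_{-z}$, at the cost of a factor $C(1+|z|)\|f\|_{C^1}$.

By Theorem \ref{thm:3} and Corollary \ref{cor}, the series \eqref{laplace} therefore converges locally uniformly near each point $ib\ne0$, and on $\{|\operatorname{Re}z|\le\eps,\ |\operatorname{Im}z|\ge B\}$. On these sets
\begin{equation}\label{poly}
|\hat\cC_g(z)|\le C(1+|z|)^4\|f\|_{C^1}\|g\|_{C^1}.
\end{equation}

Next we consider $z$ near $0$. Put $V_zh=U_zh-\tmu(U_zh)$. If $\tmu(h_0)=0$, then the functions $G_n=V_z^nh_0$ have mean zero and solve \eqref{equation}, with the constants
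$$h_{n+1}=-\tmu(U_zG_n)=-\tmu\big((1-e^{z\tau})U_zG_n\big)$$
as the remaining components of $h$. By \eqref{pairing}, $\|h\|_\varrho\le\|h_0\|_\varrho+C|z|\|G\|_*$. So for small $|z|$, Theorem \ref{thm:2} gives $\|V_z^nh_0\|_*\le Ce^{-\eps n}\|h_0\|_\varrho$. It follows that, for a scalar function $h$, the series
$$\mathcal A_zh=\sum_{n\ge0}V_z^n(h-\tmu(h)),\qquad\mathcal B_z=\sum_{n\ge0}V_z^n1$$
converge absolutely and uniformly in $\|\cdot\|_*$. We only apply to them, term by term, functionals which are bounded in this norm, and the results are holomorphic in $z$.

For $\operatorname{Re}z>0$ the numbers $m_n=\tmu(U_z^nh)$ are summable. By induction,
$$U_z^nh=V_z^n(h-m_0)+\sum_{j\le n}m_jV_z^{n-j}1 .$$
Thus $\sum_nU_z^nh=\mathcal A_zh+\mathfrak m\,\mathcal B_z$, where $\mathfrak m=\sum_nm_n$. Applying $\tmu\circ(1-U_z)$ gives
$$\mathfrak m\,\Psi(z)=\tmu(h)-\tmu\big((1-U_z)\mathcal A_zh\big),\qquad\Psi(z):=\tmu\big((1-U_z)\mathcal B_z\big).$$
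The choice $h=1$ shows that $\Psi\not\equiv0$. The choice $h=g_z$ shows that $\Psi\hat\cC_g$ extends holomorphically to a fixed disc around $0$, where it is $\cO(\|f\|_{C^1}\|g\|_{C^1})$. By ergodicity of the flow, $z\hat\cC_g(z)\to0$ as $z\downarrow0$, so $0$ is not a pole of $\hat\cC_g$. Shrink the disc so that $\Psi$ has no other zero in its closure. The maximum principle then gives \eqref{poly} in the disc.

By compactness, $\hat\cC_g$ is now holomorphic and satisfies \eqref{poly} on a strip $|\operatorname{Re}z|\le\eps$, with $\eps<1$ independent of $f$ and $g$. Let $\partial g=v\cdot\nabla_qg$, which satisfies the same assumptions as $g$. Since $\cC_g'=\cC_{\partial g}$,
$$
\hat\cC_g(z)=\sum_{k=0}^5\frac{\cC_{(1+\partial)^kg}(0)}{(1+z)^{k+1}}+\frac{\hat\cC_{(1+\partial)^6g}(z)}{(1+z)^6}.
$$
We invert the first terms explicitly, and move the line of integration for the last one to $\operatorname{Re}z=-\eps$. This gives $|\cC_g(t)|\le Ce^{-\eps t}\|f\|_{C^1}\|g\|_{C^7}$.

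Finally, let $f,g$ have $C^\gamma$ norm at most $1$, with $\mu(g)=0$. Mollify them at scale $\delta$, cut them off within distance $\cO(\delta)$ of $\partial Q$, and restore the mean of $g$ with a multiple of a fixed bump function. The new functions are bounded, are within $C\delta^\gamma$ of the old ones in $L^1$, and have $C^k$ norms $\cO(\delta^{-k})$. Hence $|\cC_g(t)|\le C(\delta^\gamma+e^{-\eps t}\delta^{-8})$. The choice $\delta=e^{-\eps t/9}$ proves Theorem \ref{thm:1}.\qed

\section{Proofs of Lemmas \ref{series} and \ref{growth}: growth of curves}\label{sec:growth}

\subsection{The adiabatic invariant}

\begin{proof}[Proof of Lemma \ref{series}]
The collisions alternate between the two walls. Let $\alpha_n=\arctan y_\pm'(s_n)\asymp s_n^{\beta-1}$. The angle between the velocity and the negative $s$-axis is $\ph_n-\alpha_n$ before the $n$th collision, and $\ph_n+\alpha_n$ after it. So $\ph_{n+1}=\ph_n+\alpha_n+\alpha_{n+1}$, which is (2). Also $\dot s$ increases at each collision, so $s$ is a convex function of time.

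If $s_1\le s_0/2$, the incoming flight crosses $\{s=2s_1\}$ inside the cusp, so its slope is $\cO(s_1^{\beta-1})$. Thus $\ph_1\le Cs_1^{\beta-1}$, and this is trivial for $s_1>s_0/2$.

Let $w=y_++y_-$ be the width of the cusp, and write $y=\chi y_+-(1-\chi)y_-$ with $\chi\in[0,1]$. We use the following form of the adiabatic invariant of \cite{Ma83,CM07}:
$$H=w^2|\dot\chi|=w\,|\dot y-k\dot s|,\qquad k=\chi y_+'-(1-\chi)y_-' .$$
On both sides of the $n$th collision it equals $H_n=w(s_n)\sin\ph_n/\cos\alpha_n$. During a flight, $\ddot s=\ddot y=0$ gives
$$\frac{d}{dt}(w^2\dot\chi)=-w\big(\chi y_+''-(1-\chi)y_-''\big)\dot s^2 .$$
So $|\dot H|\le Cs^{2\beta-2}|\dot s|$. In particular, as long as $s$ decreases from a value $s'$, the total change of $H$ is at most $C(s')^{2\beta-1}$.

Consider the collisions which occur before $s$ starts to increase. For these, $H_n\le H_1+C\sigma^{2\beta-1}\le C\sigma^{2\beta-1}$. Between them the velocity makes an angle in $[\alpha_1,\pi/2]$ with the negative $s$-axis. So $|\dot y|\ge c\sigma^{\beta-1}$, and $\sin\ph_n\ge c\sigma^{\beta-1}$ for $n\ge2$. Fix a small $\eta>0$. If $n\ge2$ and $s_n\ge\eta\sigma$, then $H_n\ge c\eta^\beta\sigma^{2\beta-1}$. If the trajectory reaches $s=\eta\sigma$, then $|k|\le C(\eta\sigma)^{\beta-1}$ at that moment, and so $H\ge c\eta^\beta\sigma^{2\beta-1}$. The later change of $H$ is at most $C(\eta\sigma)^{2\beta-1}$, which is less than half of this when $\eta$ is small.

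Hence $H_n\asymp\sigma^{2\beta-1}$ for all these collisions with $n\ge2$. It follows that $s_n\ge c\sigma^2$ throughout the series. By (2), the series is finite and $N\le C\sigma^{-C}$.

At a collision where $s$ is minimal we have $|\ph_n-\pi/2|\le\alpha_n$, so $H_n\asymp s_1^{2\beta-1}$ there even if $n=1$. Reversing time gives $H_n\asymp s_N^{2\beta-1}$ at the same collision. Thus $s_N\asymp\sigma$, and (1) and (3) follow by convexity and time reversal.

For (4), the flights with $|\dot s|\ge1/2$ last at most $2(s_1+s_N)$ in total. Any other flight lasts at most $C(s_n^\beta+s_{n+1}^\beta)\le C\sigma(\ph_{n+1}-\ph_n)$, and these bounds add up to $\cO(\sigma)$.
\end{proof}

\subsection{Distortion bounds}

Consider a $C^2$ family of rays, parametrized by $u\in I$, with $\xi,\omega>0$. Its size is $\int\omega\,du$, as before. Let a prime denote the derivative in $u$ along the wave fronts, that is, along the curves orthogonal to the rays. Put
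$$D=\max\big(|\xi'|/\xi,\ |\omega'|/\omega\big).$$
Up to sign, $\omega'=\theta''$ and $\xi'=p''+t\theta''+p\,\theta'^2$. So a standard curve, parametrized by $I$, has $D\le C/|I|$ at the ends of its chords. Conversely, a curve in $M$ with unstable tangent vectors and $D\le C/|I|$ splits into a bounded number of standard curves.

Clearly $D$ does not increase during a flight. The time $t_c$ of a collision satisfies $|t_c'|=\xi|\cot\ph|$, and differentiating \eqref{jacobi} gives
$$
(\xi^+)'=(\xi^-)'-R\xi\,t_c',\qquad(\omega^+)'=(\omega^-)'+R\big((\xi^-)'+\omega^-t_c'\big)+R'\xi .
$$
Put $s=1$ outside the cusps. Then $|d\log\cK/dr|\le C/s$ by \eqref{cusp}, and so $|R'|/R\le(C\xi/s+\omega^+)/\sin\ph$. As $R\xi=\omega^+-\omega^-$, we conclude that
\begin{equation}\label{distortion}
D^+\le D^-+C\,\frac{\omega^+-\omega^-}{\sin\ph}\Big(1+\frac{\xi}{s\,\omega^+}\Big).
\end{equation}

In the coordinates $(r,\ph)$ of its starting points, the reflected family is an increasing curve, with $r'\ge\xi$ and $\ph'\ge\omega^-$. The rays which fail to give chords lie on finitely many \emph{singular curves}. These are the sides of the rectangles $(\text{arc})\times(0,\pi)$, together with the families of rays aimed at a marked point or tangent to an arc further ahead. The latter families converge, so by \eqref{jacobi} they are decreasing curves. Hence our family meets each singular curve at most once.

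\begin{lemma}[One collision]\label{collision}
Suppose that a family of chords on $I$ has $\xi,\omega>0$ and $D\le C_1/|I|$ just before the collision. Then $I$ has a partition into intervals $J$ with
$$\sum_J|J|^{1/2}\le C|I|^{1/2},$$
on each of which the reflected rays form a family of chords with $D\le C/|J|$. On each $J$, moreover, $s$ is constant up to a bounded factor and $\xi|J|\le Cs\sin\ph$. The constants depend on $C_1$.
\end{lemma}

\begin{proof}
Fix $u\in I$. Let $\rho=\operatorname{dist}(u,\partial I)$, and let $\eta=\min(\ph,\pi-\ph)$ at $u$. The function $\omega^-$ is constant on $I$ up to a bounded factor, and $\ph'\ge\omega^-$. So $\omega^-\rho\le C\eta$. The value of $\xi$ at the collision point has logarithmic derivative at most $D+\omega^-/\sin\ph\le C/\rho$. It is therefore constant up to a bounded factor on $[u-\rho/2,u+\rho/2]$. We claim that at $u$
\begin{equation}\label{two}
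\xi\rho\le Cs\eta,\qquad\cK\xi\rho\le C\eta^2 .
\end{equation}

On one half of this interval the collisions become more nearly grazing. There the collision point travels a distance $L\ge c\xi\rho/\eta$, along which the total curvature is at most $\eta$, by \eqref{jacobi}. This gives \eqref{two} outside the cusps, and also in a cusp when $L\le s/2$. If $L>s/2$, it gives $s\cK\le C\eta$. In that case, consider the half on which the collision point moves toward the vertex. There $\ph$ changes by at most $C(\omega^-\rho+s\cK)\le C\eta$, and the point travels at most $2s$. This proves the first inequality in \eqref{two}, and the second follows from $s\cK\le C\eta$.

By \eqref{distortion} and \eqref{two}, both $D^+$ and $|(\log s)'|$ are at most $C/\rho$. Cut $I$ dyadically toward its two ends, and cut again at the bounded number of crossings with singular curves. This partition has the stated properties.
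\end{proof}

\begin{lemma}[One step]\label{step}
Let $W$ be a standard curve of size $\ell$. There is a partition of $(0,1)$ into intervals $J$, on which $\cR$ is a constant $\cR_J$ and $W_J=FW|_J$ is standard, with the following properties. Let $\Lambda_J$ be the supremum over $J$ of the expansion factor in \eqref{expand}. Then for all $K\ge1$, and for some constant $a_1>0$,
\begin{align}
\sum_{J:\,\Lambda_J\ge K}|J|\,|W_J|^{-1/2}&\le C\big(K^{-1/2}+\ell^c\big)\ell^{-1/2},\label{step1}\\
\sum_J|J|\Big(\frac{\cR_J}{\ell|J|}\Big)^{a_1}&\le C\ell^{-1/2}.\label{step2}
\end{align}
\end{lemma}

\begin{proof}
We always have $|W_J|\asymp\Lambda_J\ell|J|$. If the chords of $W$ do not end in a cusp, we apply Lemma \ref{collision} a bounded number of times. This gives $\sum|J|^{1/2}\le C$, and both estimates follow.

Suppose that they end in a cusp. Apply Lemma \ref{collision} once, to get intervals $I$ with $\sum|I|^{1/2}\le C$, and fix one of them. On it $s_1$ is comparable to a constant $\sigma$, and we put $\delta=\sigma^{\beta-1}$. By Lemma \ref{series}(1) and the last assertion of Lemma \ref{collision},
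\begin{equation}\label{depth}
\ell|I|\le C\sigma^\beta .
\end{equation}
By Lemma \ref{series}(1) and (2), there is a constant $B$ such that $\pi-\ph_n\ge B\delta$ implies $n+1<N$.

We follow the family through the cusp, and stop parts of it as they approach the exit. Let $I_1=I$. Given an interval $I_n$ on which the $n$th collision is defined, so that $\ph_n$ is monotone on it, there are three cases.
\begin{itemize}
\item If $\pi-\ph_n\ge B\delta$ on all of $I_n$, put $I_{n+1}=I_n$.
\item Otherwise, if $\pi-\ph_n\le(B+2)\delta$ on all of $I_n$, stop the whole of $I_n$.
\item Otherwise, stop the part where $\pi-\ph_n<(B+1)\delta$, and let $I_{n+1}$ be the rest.
\end{itemize}
Recall that $|\ph'|\le\omega^+\le2|\ph'|$. In the third case both parts thus have size at least $\delta$. Sizes never decrease, so every stopped interval $I'$ either equals $I$ or has size at least $\delta$. In either case, its size is at most $C\delta$ when it is stopped.

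Let $I'$ be stopped at the $n$th collision. For $2\le k\le n$ we have $k<N$, so Lemma \ref{series}(1) and (3) give $\sin\ph_k\ge c\delta$ and $s_k\sin\ph_k\ge c\sigma\delta$. The ratio $\xi/\omega$ is at most $1/R_1\le C\sigma$ after the first collision. It grows at unit rate during flights and drops at collisions, so it stays below $C\sigma$ by Lemma \ref{series}(4). Hence \eqref{distortion} reads $D^+\le D^-+C(\omega^+-\omega^-)/\delta$ at all these collisions. This telescopes, and after the $n$th collision
$$D\le C/|I|+C\omega/\delta .$$
Therefore $\int_{I'}D\le C$, so $\omega$ is constant on $I'$ up to a bounded factor. It follows that $\omega\le C\delta/|I'|$ and $D\le C/|I'|$.

Only a bounded number of collisions remain on $I'$. Indeed, for $n<k<N$ we have $\sin\ph_k\le C\delta$. So $s_k\ge c\sigma$ by Lemma \ref{series}(3), and $\ph_{k+1}-\ph_k\ge c\delta$. We cut $I'$ at the singular curves and apply Lemma \ref{collision} to the remaining collisions. This gives intervals $J\subset I'$ with $\sum|J|^{1/2}\le C|I'|^{1/2}$.

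If $I'=I$, then $I$ contributes at most $C(K\ell)^{-1/2}|I|^{1/2}$ to \eqref{step1}. Otherwise $|W_J|\ge c\delta|J|/|I'|$, and by \eqref{depth} the contribution of $I$ is at most
$$C\sum_{I'}|I'|\,\delta^{-1/2}\le C|I|\,(\ell|I|)^{-\frac12+\frac1{2\beta}}\le C|I|^{1/2}\ell^{-\frac12+\frac1{2\beta}} .$$
Summing over $I$ proves \eqref{step1}.

By Lemma \ref{series}(3) and \eqref{depth}, we have $\cR\le C(\ell|I|)^{-C}$ on $I$. At most one interval is stopped at each collision, so $\sum_{J\subset I}|J|^{1/2}$ obeys the same bound. By H\"older's inequality,
$$\sum_{J\subset I}|J|^{1-a_1}\le|I|^{1-2a_1}\Big(\sum_{J\subset I}|J|^{1/2}\Big)^{2a_1}.$$
So $I$ contributes at most $C|I|(\ell|I|)^{-Ca_1}$ to \eqref{step2}, which follows for small $a_1$.
\end{proof}

\subsection{Counting regular branches}

Fix $n\ge1$ and $\eta>0$. We call $u$ \emph{regular} if $F^nW(u)$ is defined and all collisions from the end of $W(u)$ to the end of $F^nW(u)$, inclusive, have $\sin\ph\ge\eta$. Its \emph{itinerary} is the sequence of arcs on which these collisions occur.

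\begin{lemma}[Linear complexity]\label{complexity}
If $|W|$ is small enough, depending on $n$ and $\eta$, then the regular parameters form at most $Cn$ intervals, on each of which the itinerary is constant. Here $C$ does not depend on $n$ or $\eta$.
\end{lemma}

\begin{proof}
By Lemma \ref{series}, regular trajectories keep away from the vertices of the cusps and have a bounded number of collisions, with bounds depending on $n$ and $\eta$.

Two regular parameters with the same itinerary have close trajectories when $|W|$ is small. Their corresponding chords bound a thin quadrilateral together with two pieces of arcs. The boundary of $Q$ can neither enter this quadrilateral nor have a component inside it. By induction, all parameters between the two have the same itinerary, and they are regular since $\ph$ is monotone. So it is enough to count itineraries.

Take a sequence of curves with sizes tending to zero. Passing to a subsequence, we may assume that all of them have the same set of regular itineraries, and that their lines converge to a line $L$. We have to bound this set. For each itinerary, choose on each curve a parameter which realizes it, moved slightly if needed so that its line differs from $L$. We follow the trajectories from a time $\tau_0/2$ before the first collision.

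For a fixed itinerary, the trajectories converge to a broken line with transversal reflections, several of which may occur at the same vertex. Along a subsequence, the normalized differences between the initial lines and $L$ converge to a nonzero vector. Propagate it along the broken line by \eqref{jacobi}. The resulting function $\xi$ vanishes at most once, since $|\xi|$ is strictly increasing after a zero.

Each time the broken line passes through a marked point, record on which side of the point the approximating trajectories arrive, using the sign convention for $\xi$. We pass to a subsequence along which these sides are constant. The side is the sign of $\xi$ whenever $\xi\ne0$, so the record changes sign at most once. Successive passages are separated by a time which is bounded below in terms of the table alone. Since steps have bounded duration, the record has length at most $Cn$.

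We claim that the record determines the itinerary. Between passages, the broken line is reflected at transversal collisions and goes straight through tangencies, where regular trajectories do not collide. Consider a passage through a marked point $P$, and let $\rho\to0$ be the distance from $P$ to the approximating line. After rescaling by $1/\rho$, the trajectory converges to a billiard trajectory in the tangent wedge at $P$. The reflections of the latter are determined by its direction and its side. Any further collision near $P$, at a distance much larger than $\rho$, would have $\sin\ph\to0$, and so is excluded. Finally, the arcs tell which chords belong to $M$, and hence where the itinerary ends. This proves the claim.

So an itinerary is determined by an initial sign and the place of at most one sign change. This leaves at most $2(Cn+1)$ possibilities.
\end{proof}

\subsection{Proof of Lemma \ref{growth}}

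For a collection of intervals $J$ with standard images $W_J$, write $\cZ=\sum|J||W_J|^{-1/2}$. By \eqref{step1} with $K=1$, one step multiplies $\cZ$ by at most a constant. Let $\ell=|W|$ be small. We decompose $F^{n+1}W$, with $n$ and $\eta$ to be chosen.

On a regular interval $I$, the second derivative of $F^n$ is bounded in terms of $n$ and $\eta$. By \eqref{positive},
$$|(F^nW)''|\le C|(F^nW)'|+C_{n,\eta}\ell^2\le2C|(F^nW)'|$$
when $\ell$ is small. So $F^nW|_I$ splits into at most $C$ standard curves, of size at least $c\lambda^n\ell|I|$. Apply Lemma \ref{step} once more. By Lemma \ref{complexity}, the regular intervals contribute to $\cZ$ at most
$$C\lambda^{-n/2}\ell^{-1/2}\sum_I|I|^{1/2}\le C\sqrt n\,\lambda^{-n/2}\ell^{-1/2}.$$
Fix $n$ so that this is at most $\frac14\ell^{-1/2}$.

The complement consists of at most $Cn+1$ intervals, to which we apply Lemma \ref{step} $n+1$ times. By \eqref{Rbound} and \eqref{expand}, almost every point there has expansion at least $K=c\eta^{-c}$ in one of these steps. In that step we use \eqref{step1}, together with the inequality $x^{c-1/2}\le K^{-1/2}x^{-1/2}+C_K$ for $0<x\le\pi$. Summing over the steps, these points contribute at most $C_n(K^{-1/2}\ell^{-1/2}+C_K)$. We now fix $\eta$ small, and obtain
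$$\cZ\le\tfrac12\ell^{-1/2}+C$$
for $F^{n+1}W$. With a larger $C$ this also holds when $\ell$ is not small. Iteration gives the bound on the sum in Lemma \ref{growth}.

It remains to bound the integral. Put
$$\Upsilon=\cR+\|DF\|+\max_{1\le k\le\cR}1/d\circ T^k .$$
Apply Lemma \ref{compose} to the collisions of one step. With \eqref{positive} and the derivative bounds following \eqref{area}, it gives $1/\varrho\le C(\Upsilon+1/d)^C\le C(\Upsilon+\Upsilon\circ F^{-1})^C$. In view of the first part, it is therefore enough to show that for some $a_2>0$ and every standard curve,
\begin{equation}\label{Ups}
\int_0^1\Upsilon(W)^{a_2}\,du\le C|W|^{-1/2}.
\end{equation}

Let $J$ be an interval from Lemma \ref{step}, and $\Upsilon_J=\cR_J/(\ell|J|)$. Since $|W_J|\le\pi$, we have $\cR+\|DF\|\le C\Upsilon_J$ on $J$. The change of coordinates $(r,\ph)\mapsto(\theta,p)$ has bounded derivative and Jacobian $\sin\ph$. So a chord with $d<\rho^2$ is within $C\rho$ of a singular curve in the coordinates $(r,\ph)$. For $1\le k\le\cR_J$, both coordinates of the increasing curve $T^kW|_J$ move with speed at least $c\ell$. Hence $d(T^kW)<\rho^2$ on a subset of $J$ of measure at most $C\rho/\ell$. The union of these sets over $k$ has measure at most $C\rho\Upsilon_J|J|$. It follows that $\int_J\Upsilon(W)^{a_2}\le C|J|\Upsilon_J^{2a_2}$ for $a_2\le1/4$, and \eqref{Ups} follows from \eqref{step2}.\qed

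\section{Proof of Proposition \ref{weakmix}}\label{sec:erg}

We combine the Hopf argument with a bound on the measure of short invariant manifolds, as in \cite{SC87}. This shows that the level sets of an eigenfunction have uniformly bounded perimeter. Hyperbolicity then forces the perimeter to vanish.

\subsection{Stable and unstable manifolds}

The $\delta$-neighborhood of the singular curves has measure $\cO(\delta)$. The first two derivatives of $T$ are bounded by a negative power of the distance to these curves, and the analogous statements hold for $T^{-1}$. These are the hypotheses of Katok and Strelcyn \cite[Parts I and II]{KS86}, and the Lyapunov exponents are nonzero by \eqref{expand}. By their theorems, almost every point has $C^1$ local stable and unstable manifolds, and both families are absolutely continuous. We use the following consequence. Given a null set, for almost every pair $(x,y)$ no transversal intersection of the stable manifold of $x$ with the unstable manifold of $y$ belongs to it.

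We claim that outside a set of measure $\cO(\delta)$, the unstable manifold of $x\in M$ contains a curve with unstable tangent vectors which extends to size $\delta$ on both sides of $x$. Exclude $x$ if, for some $j\ge1$, one of the chords from $F^{-j}x$ to $F^{-j+1}x$ has $d<C_1\delta\lambda^{-j}$. By \eqref{area} and invariance, this removes a set of measure $\cO(\delta)$.

By recurrence, for almost every $x$ there are arbitrarily large $n$ such that the local unstable manifold of $F^{-n}x$ has unstable tangent vectors up to a size independent of $n$. Take a piece of it which starts at $F^{-n}x$, and whose image under $F^n$ is smooth and of size at most $\delta$. By \eqref{expand}, its intermediate images in the step from $F^{-j}x$ have length at most $C\delta\lambda^{-j}$. If $C_1$ is large, they stay away from the singularities, so the piece can be extended. For large $n$ its image therefore reaches size $\delta$, which proves the claim.

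By time reversal the same holds for stable manifolds. Both kinds are graphs over $\theta$ with bounded slope. Unstable slopes satisfy $dp/d\theta\ge\tau_0/2-t_+$. Stable slopes satisfy $dp/d\theta<-t_+$, because all other vectors are expanded in the future. If $d(x)/\delta$ is large, then $t_+$ varies by less than $\tau_0/4$ on $B(x,C\delta)$. So there is a set of measure $\cO(\delta)$ such that, for $x,y$ outside it with $|x-y|<\delta$, the stable manifold of $x$ crosses the unstable manifold of $y$.

\subsection{The perimeter of a level set}

Let $f$ be an eigenfunction of $F$. It is a limit of projections of functions in $C_c(M)$ onto its eigenspace, and these projections are limits of both forward and backward twisted ergodic averages. So outside a null set, $f$ is constant along stable manifolds and along unstable manifolds.

Let $E$ be the preimage under $f$ of a Borel set. By the previous subsection,
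\begin{equation}\label{BV}
\iint_{|x-y|<\delta}|\mathbf 1_E(x)-\mathbf 1_E(y)|\,dx\,dy\le C\delta^3 .
\end{equation}
Hence the mollification of $\mathbf 1_E$ at scale $\delta$ has gradient bounded in $L^1(\{d>\delta\})$. Thus $E$ has perimeter at most $C$ in $M$, where $C$ does not depend on $E$. The sets $F^nE$ are of the same form, so they obey the same bound. Recall that for a planar set of finite perimeter, the perimeter is the length of the measure-theoretic boundary, and that this boundary is covered by countably many $C^1$ curves up to a set of length zero \cite[Ch.~5]{EG92}.

Take a small disc in $Q_0$, and let $O$ be the connected open set of oriented lines which meet it. Almost every line in $O$ determines a chord in $M$ through the disc, so we may regard $E$ as a subset of $O$. The lines within $\delta$ of a singular line have measure $\cO(\delta)$. So \eqref{BV} holds in $O$ as well, and $E$ has finite perimeter in $O$.

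Suppose that this perimeter is positive. Then the boundary of $E$ contains a subset $E'$ of a $C^1$ curve, of positive length. After shrinking $E'$, and reversing time if necessary, the tangent vectors along $E'$ satisfy $\xi\omega\ge0$ at the point of the line nearest to the center of the disc. Then $\xi\ne0$ at all later times. So if the forward trajectory of a point of $E'$ reaches a tangency or a marked point, the curve crosses that singularity transversally. There are only countably many such points.

Near any other point of $E'$, the map taking a line to the $n$th subsequent chord in $M$ is a diffeomorphism which carries $E$ to $F^nE$. This map is injective, and it expands the tangent vectors along $E'$ by at least $c\lambda^n$. So the perimeter of $F^nE$ tends to infinity, which is a contradiction.

Therefore $\mathbf 1_E$ is almost everywhere constant on $O$. Since $Q_0$ is connected and every chord in $M$ meets it, $\tmu(E)$ is $0$ or $1$. Hence $f$ is constant.\qed

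\begin{thebibliography}{BCD11}

\bibitem[BDL18]{BDL18} V. Baladi, M. F. Demers and C. Liverani. Exponential decay of correlations for finite horizon Sinai billiard flows. \emph{Invent. Math.} 211 (2018), 39--177.

\bibitem[BCD11]{BCD11} P. B\'alint, N. Chernov and D. Dolgopyat. Limit theorems for dispersing billiards with cusps. \emph{Comm. Math. Phys.} 308 (2011), 479--510.

\bibitem[BM08]{BM08} P. B\'alint and I. Melbourne. Decay of correlations and invariance principles for dispersing billiards with cusps, and related planar billiard flows. \emph{J. Stat. Phys.} 133 (2008), 435--447.

\bibitem[Ch07]{Ch07} N. Chernov. A stretched exponential bound on time correlations for billiard flows. \emph{J. Stat. Phys.} 127 (2007), 21--50.

\bibitem[CD09]{CD09} N. Chernov and D. Dolgopyat. Brownian Brownian motion I. \emph{Mem. Amer. Math. Soc.} 198 (2009).

\bibitem[CM06]{CM06} N. Chernov and R. Markarian. \emph{Chaotic Billiards}. Math. Surveys Monogr. 127, Amer. Math. Soc., 2006.

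\bibitem[CM07]{CM07} N. Chernov and R. Markarian. Dispersing billiards with cusps: slow decay of correlations. \emph{Comm. Math. Phys.} 270 (2007), 727--758.

\bibitem[CY00]{CY00} N. Chernov and L.-S. Young. Decay of correlations for Lorentz gases and hard balls. In \emph{Hard Ball Systems and the Lorentz Gas}, Encyclopaedia Math. Sci. 101, Springer, 2000.

\bibitem[CZ08]{CZ08} N. Chernov and H.-K. Zhang. Improved estimates for correlations in billiards. \emph{Comm. Math. Phys.} 277 (2008), 305--321.

\bibitem[DZ11]{DZ11} M. F. Demers and H.-K. Zhang. Spectral analysis of the transfer operator for the Lorentz gas. \emph{J. Mod. Dyn.} 5 (2011), 665--709.

\bibitem[DT14]{DT14} J. De Simoi and I. P. T\'oth. An expansion estimate for dispersing planar billiards with corner points. \emph{Ann. Henri Poincar\'e} 15 (2014), 1223--1243.

\bibitem[Do98]{Do98} D. Dolgopyat. On decay of correlations in Anosov flows. \emph{Ann. of Math.} 147 (1998), 357--390.

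\bibitem[EG92]{EG92} L. C. Evans and R. F. Gariepy. \emph{Measure Theory and Fine Properties of Functions}. CRC Press, 1992.

\bibitem[JPZ20]{JPZ20} P. Jung, F. P\`ene and H.-K. Zhang. Convergence to $\alpha$-stable L\'evy motion for chaotic billiards with several cusps at flat points. \emph{Nonlinearity} 33 (2020), 807--839.

\bibitem[JZ18]{JZ18} P. Jung and H.-K. Zhang. Stable laws for chaotic billiards with cusps at flat points. \emph{Ann. Henri Poincar\'e} 19 (2018), 3815--3853.

\bibitem[KS86]{KS86} A. Katok and J.-M. Strelcyn. \emph{Invariant Manifolds, Entropy and Billiards; Smooth Maps with Singularities}. Lecture Notes in Math. 1222, Springer, 1986.

\bibitem[Li04]{Li04} C. Liverani. On contact Anosov flows. \emph{Ann. of Math.} 159 (2004), 1275--1312.

\bibitem[Ma83]{Ma83} J. Machta. Power law decay of correlations in a billiard problem. \emph{J. Stat. Phys.} 32 (1983), 555--564.

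\bibitem[MV20]{MV20} I. Melbourne and P. Varandas. Convergence to a L\'evy process in the Skorohod $M_1$ and $M_2$ topologies for nonuniformly hyperbolic systems, including billiards with cusps. \emph{Comm. Math. Phys.} 375 (2020), 653--678.

\bibitem[Re95]{Re95} J. Reh\'a\v cek. On the ergodicity of dispersing billiards. \emph{Random Comput. Dynam.} 3 (1995), 35--55.

\bibitem[SC87]{SC87} Ya. G. Sinai and N. Chernov. Ergodic properties of certain systems of two-dimensional discs and three-dimensional balls. \emph{Russian Math. Surveys} 42 (1987), 181--207.

\bibitem[Ts10]{Ts10} M. Tsujii. Quasi-compactness of transfer operators for contact Anosov flows. \emph{Nonlinearity} 23 (2010), 1495--1545.

\bibitem[Zh17]{Zh17} H.-K. Zhang. Decay of correlations for billiards with flat points II: cusps effect. \emph{Contemp. Math.} 698 (2017); arXiv:1605.07714.

\end{thebibliography}

\end{document}
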